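# Poisson statistics at the spectral edge of random band matrices in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the top of the spectrum of a complex Gaussian band matrix with bandwidth $W$ on $(\mathbb Z/L\mathbb Z)^d$, for $d=2,3$ and $L^\delta\le W\ll L^{1-d/6}$. The distance from the largest eigenvalue to the edge of the semicircle law is given by a sharp Gagliardo–Nirenberg constant. The top eigenvalues converge to a Poisson process, the largest has a Gumbel limit, and their eigenvectors are localized.

## 1. Introduction

Random band matrices interpolate between Wigner matrices and the Anderson model. Let $S$ be a probability distribution on $\mathbb Z^d$, invariant under permutations and sign changes of the coordinates, such that
$$c_0W^{-d}\mathbf 1\{|x|\le c_0W\}\le S(x)\le c_0^{-1}W^{-d}\mathbf 1\{|x|\le W\}.\tag{1.1}$$
Here $|\cdot|$ is the maximum norm and $c_0>0$ is fixed. Put $\sigma^2=\sum_xx_1^2S(x)\asymp W^2$. The band matrix on $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ is the centered Hermitian Gaussian matrix $H$ with
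$$\mathbb E H_{xy}H_{x'y'}=S(x-y)\,\delta_{xy'}\delta_{yx'}.$$
Its eigenvalues are $\lambda_1\ge\lambda_2\ge\cdots$, with unit eigenvectors $v_1,v_2,\dots$. For large $W$ they follow the semicircle law on $[-2,2]$.

The edge is expected to pass from Tracy–Widom to Poisson statistics as $W$ falls below $L^{1-d/6}$. For $d=1$, Sodin [16] located this threshold, following physical work of Silvestrov [15], and he asked for an extension to higher dimensions.

Liu and Zou [12] treated $d\le3$ with unimodular entries. Above the threshold they obtained Tracy–Widom statistics. Below it they showed that certain polynomial moments factorize, which suggests a Poisson limit. That result concerns a window containing a diverging number of eigenvalues and does not identify the law of the largest ones. A Gumbel limit appears as a prediction in their later paper [13].

For Gaussian block models with $d\le2$, Yang and Yin [18] proved that all eigenvectors are delocalized above the threshold, and stated localization at the edge below it as a conjecture. Other regimes are studied in [4] (large deviations for a macroscopic profile) and [6] (the bulk in $d=1$).

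This paper settles the Poisson side for the extreme eigenvalues of the Gaussian model in dimensions two and three. We assume throughout that
$$d\in\{2,3\},\qquad L\to\infty,\qquad W\ge L^\delta,\qquad W/L^{1-d/6}\to0,\tag{1.2}$$
for a fixed $\delta>0$. Set $\gamma=3-d/2$ and
$$\kappa_d=\sup\big\{\|h\|_3^2:\ h\in H^1(\mathbb R^d),\ \|h\|_2^2+\|\nabla h\|_2^2=1\big\},\tag{1.3}$$
$$I(\theta)=\frac{2^{3-d}\sigma^d}{6\kappa_d^3}\,\theta^\gamma,\qquad T=d\log\frac{L}{W^{6/(6-d)}}.$$
Then $T\to\infty$. Define $\theta_L$ by $I(\theta_L)=T$.

**Theorem 1.1.** *In probability,*
$$\lambda_1-2\sim\theta_L^2=\big(3\cdot2^{d-2}\kappa_d^3\,T\sigma^{-d}\big)^{4/(6-d)}.$$

**Theorem 1.2.** *Let $a_L=2\theta_L^2/(\gamma T)$. There are numbers $b_L=2+(1+o(1))\theta_L^2$ such that, for each $k$, the vector $((\lambda_i-b_L)/a_L)_{i\le k}$ converges in law to the $k$ largest points of a Poisson process of intensity $e^{-y}dy$. In particular,*
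$$\mathbb P(\lambda_1\le b_L+a_Ly)\to\exp(-e^{-y}).$$

**Theorem 1.3.** *For each $k$ there are random sites $x_1,\dots,x_k$ such that*
$$\sum_{|x-x_i|\le T^7W^{6/(6-d)}}|v_i(x)|^2\to1\quad\text{in probability},\qquad i\le k.$$
*The points $x_i/L$ converge to independent uniform points, independent of the limit in Theorem 1.2.*

Since $L=e^{T/d}W^{6/(6-d)}$, the radius in Theorem 1.3 is $o(L)$ however slowly $W/L^{1-d/6}$ tends to zero. The power of $T$ is not optimized. The centering $b_L$ is defined as a quantile, and we do not compute it to precision $a_L$. We do not treat real symmetric matrices, whose edge requires a renormalization [12].

The restriction $d\le3$ makes the Green function locally square integrable. The predicted picture must in fact change for $d\ge5$. Indeed, $L^{-d}\operatorname{tr}H$ is independent of the traceless part of $H$, and its standard deviation, of order $(LW)^{-d/2}$, exceeds the Tracy–Widom scale $L^{-2d/3}$ whenever $W\ll L^{1/3}$.

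Our method comes from Chen's study [2] of Brownian motion in a generalized Gaussian potential. Following Gärtner and König [9], he reduces a principal eigenvalue to a maximum over small boxes. In each box he bounds a Gaussian supremum over the Sobolev sphere. After rescaling, its mean is negligible and its variance is a Gagliardo–Nirenberg constant, so concentration gives the exact tail. Concentration applied directly to $\lambda_1$ only resolves the much larger scale $(T/W^d)^{1/2}$. Three additions make Chen's argument work here.

(1) *An auxiliary field.* As in [7, 12, 16], we expand Chebyshev moments in maps. The dominant maps are the Wick diagrams of $\int\zeta^3$ for a Gaussian field $\zeta$, and we apply Chen's argument to $\|\zeta\|_3$. The link between large diagrams and a variational problem goes back to Lipatov [11].

(2) *Removal of the singularity.* For $d\ge2$ the limiting covariance of $\zeta$ is infinite on the diagonal. We smooth each diagram by covering it with two trees, without changing the leading constant.

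(3) *Separation of the two top eigenvalues.* We insert $T/(\log T)^{1000}$ extra traces into the moment. A second large eigenvalue would nearly double each of them. In the expansion, each trace becomes a cycle controlled by the single top eigenvalue of a Birman–Schwinger operator, which rules this out.

## 2. Gaussian supremum

Constants $c,C>0$ may depend on $d,c_0,\delta$ and on constants implied by $\asymp$, and they may change from line to line. By (1.2), $T\le C\log W$ and $\theta_L\le W^{-1/2}$ for large $L$.

### 2.1. Kernels

For $0<\theta\le3$ put
$$\ell=\ell(\theta)=\frac{\sigma}{2\sqrt\theta},\qquad \Theta=(2\theta)^3\ell^d=6\kappa_d^3I(\theta).$$
On a lattice torus of side at least $c\ell$, we measure lengths in units of $\ell$. We regard lattice functions as step functions on the resulting continuous torus, so that $\int=\ell^{-d}\sum$. Write $S$ also for the transition matrix, and set
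$$G_\mu=2\theta\ell^d\sum_{j\ge1}e^{-2j\mu\theta}S^j,\qquad R_\mu=(\mu-\Delta)^{-1}.$$
For a symmetric kernel $k$, let $[k]_p=\sup_x\|k(x,\cdot)\|_p$, and let $\|k\|_*$ be its norm from $L^{3/2}$ to $L^3$. Young's inequality gives $\|k\|_*\le[k]_{3/2}$.

**Lemma 2.1.** *We have $[G_1]_1\le1$, $[G_1]_2\le C$ and $[G_1]_\infty\le C\theta^{-3/4}$. For $1\le\mu\le1/\theta$, we have $[G_\mu-R_\mu]_2\le C\theta^{1/4}$.*

*Proof.* By (1.1), $\sum_xS(x)^2\le CW^{-d}$, and on $[-\pi,\pi]^d$,
$$1-\hat S(p)=\tfrac12\sigma^2\|p\|^2+O(W^4\|p\|^4),\qquad 1-|\hat S(p)|\ge c\min(1,W^2\|p\|^2).\tag{2.1}$$
At frequency $q=\ell p$, the symbol of $G_\mu$ is therefore $(\mu+\|q\|^2)^{-1}+O(\theta)$ if $\|q\|\le\theta^{-1/2}$, and $O(\theta|\hat S(p)|)$ otherwise. Both $L^2$ bounds follow from Plancherel's identity, since $d\le3$. The $L^1$ bound is a geometric sum. For the uniform bound, apply Cauchy–Schwarz to $G_1=e^{-2\theta}(2\theta\ell^dS+SG_1)$. ∎

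### 2.2. The auxiliary field

Put $A=(\log T)^2$ and $B=A^{10}$, and fix three integers:
$$n_0=\lceil T^{-1/10}\ell(\theta_L)\rceil,\qquad N_0=n_0\lceil AT^{1/10}\rceil,\qquad N=N_0\lceil T^6\rceil.$$

**Lemma 2.2.** *Let $X$ be the supremum of a symmetric family of centered, jointly Gaussian variables with variances at most $v\asymp1$. If $\mathbb EX\le T^{1/4}$, then*
$$\mathbb EX^p\le(pv/e)^{p/2}e^{CT^{3/4}},\qquad 1\le p\le CT.$$

*Proof.* Gaussian concentration gives $\mathbb P(X>\mathbb EX+t)\le e^{-t^2/2v}$. Hence $\mathbb E(X-\mathbb EX)_+^p\le(2v)^{p/2}\Gamma(p/2+1)$. Now use Minkowski's inequality and Stirling's formula. ∎

Take $\theta\asymp\theta_L$ and divide $\mathbb T_{N_0}$ into cells of side $n_0$. In units of $\ell$, the torus has side of order $A$ and the cells have side $\varepsilon\asymp T^{-1/10}$. On a pair of cells $J\times J'$ define
$$\bar G_\mu=\max_{x\in J}\Big(\operatorname*{average}_{y\in J'}G_\mu(x,y)^2\Big)^{1/2},\qquad k_\mu=\bar G_\mu+2\eta,\qquad \eta=T^{-1/2}.$$
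These kernels are symmetric, by reflection. We use the norm $\|\zeta\|=\max(\|\zeta\|_3,\kappa_d^{1/2}\|\zeta\|_2)$.

**Lemma 2.3.** *Let $1\le\mu\le T$.*

*(a) We have $[k_\mu-R_\mu]_2\le T^{-c}$, $[k_\mu]_3\le C\log T$ and $\|k_\mu\|_*\le\kappa_d\mu^{-\gamma/3}+T^{-c}$.*

*(b) There is a complex Gaussian field with $\mathbb E\zeta(x)\zeta(y)=k_1(x,y)$ and*
$$\mathbb E\|\zeta\|^p\le(p\kappa_d/e)^{p/2}e^{T^{1-c}},\qquad 1\le p\le CT.$$
*The same holds for $k_1+ek_\mu$, with $\kappa_d(1+e\mu^{-1/2})$ in place of $\kappa_d$ on the right.*

*(c) If $\mu=1+1/(2B)$, then for every bounded $\zeta$ and every $j\ge2$,*
$$|\operatorname{tr}(k_\mu\zeta)^j|\le\big((1-c/B)^j+C(0.9)^j\big)(\kappa_d\|\zeta\|)^j.$$

*Proof.* (a) By Lemma 2.1, replacing $G_\mu$ by $R_\mu$ changes $\bar G_\mu$ by at most $C\varepsilon^{-d/2}\theta^{1/4}\le W^{-c}$. The first two bounds then follow from $R_\mu(x)\le C|x|^{-d/3}$ and $|\nabla R_\mu(x)|\le C|x|^{1-d}$, treating $|x|\le C\varepsilon$ separately. The third follows from Lemma A.3 and scaling.

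(b) Write $k_1=k_+-k_-$ in terms of its positive and negative spectral parts. Let $\zeta=\zeta_++i\zeta_-$, where $\zeta_\pm$ are independent real fields with covariances $k_\pm$. Since $R_1$ is positive definite, $\|k_-\|_{\rm HS}\le\|k_1-R_1\|_{\rm HS}$. Invariance under cell translations then gives $[k_-]_2\le T^{-c}$.

By duality, $\|\zeta_+\|+\|\zeta_-\|$ is a Gaussian supremum with variances at most $\kappa_d+T^{-c}$. The fields are constant on cells and have pointwise variance $O(\varepsilon^{-d})$, so its mean is at most $T^{1/4}$. Apply Lemma 2.2. The second kernel is treated identically, using $\gamma/3\ge1/2$.

(c) We may replace $\zeta$ by $|\zeta|$. The top eigenvalue of $|\zeta|^{1/2}k_\mu|\zeta|^{1/2}$ is at most $\|k_\mu\|_*\|\zeta\|_3\le(1-c/B)\kappa_d\|\zeta\|$. Since $\|k_\mu-R_1\|_*=o(1)$, Lemma A.3 bounds the others in modulus by $(2^{-1/3}+o(1))\kappa_d\|\zeta\|$. Their squares sum to at most $[k_\mu]_2^2\|\zeta\|_2^2\le C\|\zeta\|^2$. ∎

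## 3. Upper bounds

### 3.1. Expansion in maps

Define polynomials in $x=2\cos\phi$ by
$$\mathsf T_j=2\cos j\phi,\quad \mathsf U_j=\frac{\sin(j+1)\phi}{\sin\phi},\quad D_n=\sum_{|j|\le n}e^{ij\phi},\quad P_n=\Big(\frac{D_n}{2n+1}\Big)^2.$$

A *map* is a graph with a cyclic order of the half-edges at each vertex. Its *order* is $s=|E|-|V|$. A connected map of genus $g$ has $s+2-2g$ faces. The weight $w(M)$ is the sum, over all labelings of the vertices by sites, of the product of $S$ over the edges.

Wick's formula writes the expectation of a product of traces as a sum of $w(M)$ over orientable gluings of polygons. A leaf arises when two consecutive sides are glued, and it contributes $\sum_yS(x-y)=1$. Now $\mathsf U_j$, and $\mathsf T_j$ for $j\ge3$, equal $\sum_m(-1)^{|m|}x^{j-2|m|}$, where $m$ runs over matchings of a path, respectively a cycle, with $j$ vertices. Inclusion–exclusion therefore removes the leaves.

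For polynomials $q^{i}=q^i_0+\sum_{j\ge1}q^i_j\mathsf T_j$ we obtain
$$\mathbb E\prod_i\operatorname{tr}q^i(H)=\sum_M\frac{w(M)}{|\operatorname{Aut}M|}\prod_ia_i(|F_i|).\tag{3.1}$$
The sum is over leafless maps with labeled faces $F_i$, and $a_i(j)=jq^i_j$ for $j\ge1$. Isolated vertices are allowed, with $a_i(0)=q_0^i-q_2^i$. Products of entries of $\mathsf U_j(H)$ have the same kind of expansion, with leaves allowed only at the corners separating the factors.

Suppressing the vertices of degree two produces the *scheme* of a map. Summing over all subdivisions of a scheme, with a factor $e^{-2\theta}$ per edge, gives
$$\Theta^{-s}(2\theta)^{2|E|-3|V|}\int\prod_{E}G_1.\tag{3.2}$$
The *excess* of the scheme is $\xi=\sum_v(\deg v-3)_+$.

**Lemma 3.1.** *On a torus of side $N'\ge W\sqrt n$, put $\nu=n^\gamma/W^d$ and*
$$\mathcal R_s=\Big(\frac{N'}{W\sqrt n}\Big)^dC^{s+2}\Big(\frac{\nu}{(s+2)^{\gamma-1}}\Big)^s.$$
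*Consider connected maps of order $s$ with at most $n$ edges.*

*(a) For $s\ge0$, summing over leafless maps with unlabeled faces,*
$$\sum_M\frac{w(M)}{|\operatorname{Aut}M|}\prod_F\frac{|F|}n\le\mathcal R_s.$$

*(b) For $s\ge-1$, sum over one-face maps with two distinguished corners and no leaves elsewhere. Let $w_r$ count only labelings that reach distance greater than $r$ from the first corner. Then*
$$n^{-4}\sum_Mw_r(M)\le\mathcal R_s\exp\Big(-\frac{cr}{(s+2)W\sqrt n}\Big).$$

*Proof.* Take $\theta=(s+2)/n$. Inserting $e^{-2\theta}$ on each edge costs $C^{s+2}$. In (a), choose a corner in each face and attach a pendant path of any length, using $n^{-1}\le C\theta^2\sum_{l\ge1}e^{-2l\theta}$. In (b), attach one pendant edge at each distinguished corner.

In both cases we must bound $\theta^{2k}$ times (3.2) for schemes with $k\le2(s+2)$ leaves, at least one in every face. These schemes satisfy
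$$2|E|-3|V|=\xi-2k,\qquad |E|\le C(s+2).$$
No vertex of degree three carries a loop, because such a loop would bound a face without a leaf.

By Lemma A.1, two spanning trees cover all but $\xi$ edges. Bound the uncovered edges by $[G_1]_\infty$. Apply Cauchy–Schwarz to the two trees, splitting the kernel of a common edge into two square roots. The integral is at most $(N'/\ell)^dC^{|E|}\theta^{-3\xi/4}$, and the factor $\theta^\xi$ absorbs the last term. By Lemma A.2 there are at most $C^{s+2}(s+2)^s$ schemes. Since $\Theta\asymp(s+2)^\gamma/\nu$, this gives $\mathcal R_s$.

In (b), some scheme edge is a path that travels a distance $r'\ge cr/(s+2)$. Stop it when it first travels $r'-W$. An exponential supermartingale bounds the discounted mass of the stopped paths by $Ce^{-cr'/\ell}$. By the Markov property, all three norms of that edge's kernel gain this factor. ∎

### 3.2. Sharp bounds in one box

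Until the end of Section 4, $H$ is the band matrix on $\mathbb T_N$. Put
$$Y_n=\operatorname{tr}P_n(H)^2,\qquad\Lambda(n)=\sup_{\theta>0}\{4n\theta-I(\theta)\}.$$
The function $\Lambda$ is superadditive, and $\Lambda(n)=(\gamma-1)I(\theta)$ when $4n\theta=\gamma I(\theta)$.

**Proposition 3.2.** *Uniformly for $n\asymp T/\theta_L$ and $\theta\asymp\theta_L$,*
$$\mathbb EY_n^k\le\exp\{\Lambda(kn)+T^{1-c}\},\qquad k=1,2,3,\tag{3.3}$$
$$\mathbb P(\lambda_2\ge2\cosh\theta)\le\exp\{-I(\theta)-cTA^{-500}\}.\tag{3.4}$$

*Proof. Step 1: the test polynomial.* Write $D_n^4=d_0+\sum_jd_j\mathsf T_j$. The coefficient $d_j$ counts representations of $j$ as a sum of four integers in $[-n,n]$. Thus it vanishes for $j>4n$, and otherwise
$$d_j\le(2n+1)^3,\qquad d_j\le\binom{4n-j+3}{3},$$
with equality in the second bound for $j\ge2n$. Also
$$0\le d_0-d_2=\frac1{2\pi}\int_{-\pi}^{\pi}D_n^4(1-\cos2\phi)\,d\phi\le Cn.$$
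We call a face coming from $Y_n$ *long*. For $j\ge1$, its weight is at most $\frac j{2n}\mathbf 1\{j\le4n\}$.

Let $\theta'=\theta(1+1/B)$ and
$$Q=\sum_{A\le4m\theta\le B}\frac{\theta'^4}{m}e^{-4m\theta'}D_m^4.$$
This polynomial is nonnegative on $\mathbb R$ and increasing on $[2,\infty)$. Since $D_m(2\cosh\theta)\sim e^{m\theta}/\theta$ in the range of summation,
$$Q(2\cosh\theta)\ge(1-o(1))\log(B/A)=(0.9-o(1))\log B.\tag{3.5}$$
We call a face coming from $\operatorname{tr}Q(H)$ *marked*. The two bounds on $d_j$ show that its weight satisfies
$$a(j)\le\min\big\{(1+o(1))e^{-j\theta'},\ j\theta e^{-A/2}\big\}\,\mathbf 1\{j\le B/\theta\},\qquad j\ge1.\tag{3.6}$$
An isolated vertex contributes at most $T^C$ for a long face and $T^Ce^{-A}$ for a marked face.

Set $f=\lfloor TA^{-500}\rfloor$ and $I=I(\theta)$. Suppose that $4kn\theta=\gamma I+O(1)$. Let $Z_q$ be the part of (3.1) given by connected maps with $k$ long faces and $q\le f$ marked faces. Steps 2–6 prove
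$$Z_q\le\big((1+o(1))\log B\big)^q\exp\{(\gamma-1)I+T^{1-c}\}.\tag{3.7}$$

*Step 2: restricting the order.* These maps have at most $CT/\theta$ edges. By Lemma 3.1(a), order $s$ contributes at most
$$T^C\big(CT/(s+2)\big)^{(\gamma-1)s}.$$
The factors $e^{-A/2}$ in (3.6) pay for labeling the faces. For a sufficiently small constant $c_1$, we may therefore assume $c_1T\le s\le T/c_1$.

*Step 3: folding.* As in Donsker and Varadhan [3], project $\mathbb T_N$ onto $\mathbb T_{N_0}$. For a connected map with one label fixed, this projection is injective on labelings of nonzero weight and preserves that weight. We may thus work on $\mathbb T_{N_0}$ at a cost of $T^C$.

Put $\vartheta=\theta s/I$, and from now on use the kernels and the number $\Theta$ associated with $\vartheta$. Bound the weight of a long face by $2e^{\vartheta(4n-j)}$. For a marked face, (3.6) gives two bounds:
$$a(j)\le(1+o(1))e^{2B(s/I-1)_+}e^{-j\vartheta(1+1/B)},\tag{3.8}$$
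$$a(j)\le e^{CBA^{300}}e^{-2j\vartheta A^{300}}.\tag{3.9}$$
Set aside the prefactors. Those from the long faces have product at most $Ce^{\gamma s}$.

Summing over subdivisions now gives at most (3.2), with $G_\mu$ on the edges bordering a marked face. Here $\mu=1+1/(2B)$ if we use (3.8), and $\mu=A^{300}$ if we use (3.9).

A one-sided face of the scheme needs a different bound. For such a face we retain the factor $Cj\vartheta/T$ from Step 1. The other side of its bounding loop supplies $e^{-j\vartheta}$. The kernel of that loop is then replaced by a constant at most
$$\frac CT\,\vartheta^2\ell^d\sum_jje^{-j\vartheta}S^j(x,x)\le\frac CT\le\eta.$$
The first inequality follows from Lemma 2.1 at $\vartheta/2$ and the identity $\sum jz^j=\sum z^j+(\sum z^j)^2$, with sums over $j\ge1$.

*Step 4: smoothing and reduction to cubic maps.* Remove the loops at vertices of degree three, all of which bound one-sided faces. By Lemma A.1, all but $\xi$ of the remaining edges split into two forests.

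Fix the cell of every vertex and apply Cauchy–Schwarz to these forests. Averaging over their leaves one at a time replaces each kernel $G$ by $\bar G$. Use the uniform bound of Lemma 2.1 on the uncovered edges. The scheme then contributes at most
$$\Theta^{-s}(CT^{1/2}\vartheta^{1/4})^\xi\int\prod_E(\bar G+\eta),$$
where loops bounding one-sided faces still have weight $\eta$.

Replace each vertex of degree $j>3$ by a fixed planar trivalent tree with $j-3$ internal edges. This preserves the faces and gives a cubic map with $2s$ vertices. Give the $\xi$ new edges the constant kernel $\eta$. Restricting each new vertex to the cell of the original vertex costs $(\eta\varepsilon^d)^\xi$. This is affordable because $CT^{1/2}\vartheta^{1/4}\le\eta\varepsilon^d$.

The cubic map and its set of new edges determine the scheme. Sum over these sets, counting maps rooted at a half-edge to account for automorphisms. Up to a factor $3$, we are left with
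$$\sum_{M\ \rm cubic}\frac{\Theta^{-s}}{|\operatorname{Aut}M|}\int\prod_Ek_e.\tag{3.10}$$
Here loops have weight $\eta$. For other edges, $k_e=k_\mu$ if $e$ borders a marked face, and $k_e=k_1$ otherwise.

Let $\mathcal K$ be the submap formed by the edges bordering marked faces. It has $t$ vertices of degree three and $l$ of degree two. Each of the latter has one further half-edge, which we call a *leg*. The number $t$ is determined by the scheme, so we may choose between (3.8) and (3.9) according to its value. Put $t_0=TA^{-100}$.

*Step 5: the case $t>t_0$.* Use (3.9). At least $t_0$ edges belong to $\mathcal K$. Give each an extra factor $e$, and sum over all possible edge subsets. Wick's formula bounds this part of (3.10) by
$$(q+3)!\,e^{-t_0}\frac{\Theta^{-s}}{(2s)!}\,\mathbb E\Big(\frac13\int\zeta^3\Big)^{2s},$$
where $\zeta$ has covariance $k_1+ek_\mu$. Apply Lemma 2.3(b) and include the prefactors in (3.9). The result is at most
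$$\Big(\frac{s}{eI(\vartheta)}\Big)^s\exp\{-t_0+CTA^{-150}\}\le\Big(\frac{s}{eI(\vartheta)}\Big)^s.\tag{3.11}$$

*Step 6: the case $t\le t_0$.* Use (3.8), and let $\zeta$ have covariance $k_1$. Write $\mathcal K(\zeta)$ for the integral associated with $\mathcal K$, with a factor $\zeta$ at each leg.

There are $u=2s-l-t$ vertices outside $\mathcal K$. Allow all pairings of their half-edges and the legs. Since $k_1\ge\eta$ pointwise, Wick's formula bounds the contribution of $\mathcal K$ by
$$\frac{C\Theta^{-s}}{|\operatorname{Aut}\mathcal K|\,u!\,3^u}\,\mathbb E\Big[\mathcal K(\zeta)\Big(\int\zeta^3\Big)^u\Big].\tag{3.12}$$

The degree in $\zeta$ is $p=3u+l=2(u+s')$, where $s'=s-t/2$. The expression $(p/e)^{p/2}(3u/e)^{-u}$ increases with $u$ on $[0,2s']$. Hence
$$\frac{(p/e)^{p/2}}{u!\,3^u}\le(6s'/e)^{s'}\le(6s/e)^{s-t/2}.$$
By Lemma 2.3(b), (3.12) is at most
$$e^{T^{1-c}}\Big(\frac{s}{eI(\vartheta)}\Big)^s\frac{\omega(\mathcal K)}{|\operatorname{Aut}\mathcal K|},\qquad\omega(\mathcal K)=\Big(\frac CT\Big)^{t/2}\sup_\zeta\frac{|\mathcal K(\zeta)|}{(\kappa_d\|\zeta\|)^l}.$$
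The weight $\omega$ is submultiplicative over components. We sum over possible components, with unlabeled marked faces and a factor $y\in[1,f]$ for each.

A component without trivalent vertices is a cycle with a marked face on one side and $j$ legs on the other. It has $j$ automorphisms. The loop $j=1$ has $\omega=o(1)$. By Lemma 2.3(c), cycles contribute at most
$$y\sum_{j\ge1}\frac{(1-c/B)^j+C(0.9)^j}{j}\le y(\log B+C).$$

Now take a component with $2r\ge2$ trivalent vertices and suppress its other vertices. The legs on a resulting edge all lie on its unmarked side. If there are $b\ge1$ of them, its kernel satisfies
$$|k_\mu(\zeta k_\mu)^b(x,x')|\le[k_\mu]_3^2\,\|k_\mu\|_*^{b-1}\|\zeta\|_3^b.$$
After division by $(\kappa_d\|\zeta\|)^b$, the sum over $b$ is at most $CAB$.

Loops without legs have weight $\eta$. For the other edges without legs we use Finner's inequality [8]: on a product probability space, $\int\prod|h_i|\le\prod\|h_i\|_3$ if each coordinate occurs in at most three factors. The volume is $O(A^3)$, so the total $\omega$ over all placements of legs is at most $(A^{50}/T)^r$.

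At least one boundary cycle of the component is unmarked. Otherwise the component would be the whole map, which has a long face. A component of genus $g$ therefore has at most $r+1-2g$ marked faces. By Lemma A.2, all such components contribute at most
$$\sum_{1\le r\le t_0}(CA^{50}/T)^r\max(r,y)^{r+1}=o(y).$$

The exponential formula, with $y=\max(1,q/\log B)$, now gives
$$\sum_{\mathcal K}\frac{\omega(\mathcal K)}{|\operatorname{Aut}\mathcal K|}\le q!\,y^{-q}e^{y(\log B+C)}\le T^C\big((1+o(1))\log B\big)^q.$$
It remains to restore the prefactors. We have
$$e^{\gamma s}\Big(\frac{s}{eI(\vartheta)}\Big)^s=e^{(\gamma-1)s(1-\log(s/I))}\le e^{(\gamma-1)I-c(s-I)^2/T},$$
and
$$2qB(s/I-1)_+-c(s-I)^2/T\le C(qB)^2/T=o(q).$$
Summing over $s$ and including (3.11) proves (3.7).

*Step 7: conclusion.* Taking $q=0$ and using superadditivity of $\Lambda$ gives (3.3).

A component with $r\le f$ marked faces and no long face has at most $rB/\theta$ edges. In Lemma 3.1(a) we then have $\nu^{1/(\gamma-1)}\le Cr$. These components contribute at most
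$$r!\,(CrBe^{-A/2})^rT^C\le e^{-rA/3}.$$
Summing over set partitions gives $\mathbb E(\operatorname{tr}Q(H))^r\le1$ for $r\le f$.

Take $k=1$. Then
$$\mathbb E\big[Y_n(\operatorname{tr}Q(H))^f\big]\le\sum_q\binom fqZ_q\le(1.1\log B)^fe^{(\gamma-1)I+T^{1-c}}.$$
On $\{\lambda_2\ge2\cosh\theta\}$ we have $Y_n\ge cT^{-4}e^{\gamma I}$, and (3.5) gives $\operatorname{tr}Q(H)\ge1.7\log B$. Markov's inequality yields (3.4), because $T^{1-c}=o(f)$. ∎

## 4. Lower bounds

**Lemma 4.1.** *Uniformly for $n\asymp T/\theta_L$, we have $\mathbb EY_n\ge\exp\{\Lambda(n)-T^{1-c}\}$.*

*Proof.* Fix $\theta\asymp\theta_L$ and write $I=I(\theta)$. Choose an even integer $j_0$ with $\varepsilon:=2j_0\theta\asymp T^{-1/10}$. For $\mu\in[1/2,2]$ put
$$K_\mu=2\theta\ell^d\sum_{j\ge j_0}e^{-2j\mu\theta}S^j.$$
This kernel is nonnegative and positive semidefinite. Restrict it to a cube $J$ of side $A$, in units of $\ell$. By Fourier inversion and (2.1), it differs uniformly by $O(W^{-c}+e^{-T})$ from the kernel $\int_\varepsilon^\infty e^{-\mu t}e^{t\Delta}dt$ on $\mathbb R^d$.

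The supremum (1.3) is attained by a positive, exponentially decaying function [1, 17]. It follows that on $J$,
$$e^{-CA}\le K_\mu\le CT^{1/20},\qquad v_\mu:=\|K_\mu\|_*=\kappa_d\mu^{-\gamma/3}+O(T^{-c}).\tag{4.1}$$

Let $z_{s,F}(\mu)$ be the sum of $\Theta^{-s}|\operatorname{Aut}M|^{-1}\int_{J^{2s}}\prod K_\mu$ over cubic maps with $2s$ vertices and $F$ faces, connected or not. Let $X$ be the Gaussian field of Hermitian $k\times k$ matrices with
$$\mathbb EX_{ab}(x)X_{a'b'}(y)=K_\mu(x,y)\delta_{ab'}\delta_{ba'}.$$
For $s\asymp T$ and $k=1,2$, we claim that
$$\sum_Fk^Fz_{s,F}(\mu)=\frac{\Theta^{-s}}{(2s)!}\mathbb E\Big(\frac13\int_J\operatorname{tr}X^3\Big)^{2s}=\Big(\frac{s}{eI\mu^\gamma}\Big)^se^{O(T^{1-c})}.\tag{4.2}$$

The first equality is Wick's formula. The upper bound follows from Lemma 2.2 applied to the $L^3$ norm of $|X|_{\rm HS}$. The relevant variance is $v_\mu$ for both values of $k$, because $K_\mu$ is nonnegative.

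For the lower bound it suffices to take $k=1$. Choose $\psi\ge0$ with $\|\psi\|_{3/2}=1$ and $\langle\psi,K_\mu\psi\rangle=v_\mu$. Write $X=Gh+X'$, where $G=v_\mu^{-1/2}\int\psi X$ is standard normal and $X'$ is independent of $G$. Then $h\ge0$ and $\|h\|_3^2\ge v_\mu$. The two terms in
$$\mathbb E\Big[\int X^3\,\Big|\,G\Big]=G^3\int h^3+3G\int h\operatorname{Var}X'$$
have the same sign. Jensen's inequality gives $\mathbb E(\int X^3)^{2s}\ge(6s-1)!!\,v_\mu^{3s}$, which proves (4.2).

Comparing $k=1$ with $k=2$ shows that maps with $F\le CT^{1-c}$ carry at least half of $\sum_Fz_{s,F}(1)$.

Two different faces can be merged by inserting a vertex on a side of each and joining the new vertices through those faces. On labeled maps this operation is injective if the new vertices receive the last labels. By (4.1),
$$z_{s+1,F-1}(1)\ge e^{-CA}z_{s,F}(1).$$
Start from $s=\lceil I\rceil$ and merge all faces. After decreasing $c$, we find $s'=I+O(T^{1-c})$ such that
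$$z_{s',1}(1)\ge e^{-I-T^{1-c}},\qquad z_{s',1}(\mu)\le\mu^{-\gamma I}e^{-I+T^{1-c}}.$$

Write $z_{s',1}(\mu)=\sum_j\beta_je^{-j\mu\theta}$, where $j$ is the perimeter of the subdivided map. Put $\varrho=T^{-c/3}$. Chernoff's bound with $\mu=(1\pm\varrho)^{-1}$ shows that at least half of $z_{s',1}(1)$ comes from $|j\theta-\gamma I|\le\varrho\gamma I$. Over that range,
$$\sum_j\beta_j\ge e^{(\gamma-1)I-C\varrho T}.$$

Given $n$, choose $\theta$ so that $4n\theta=(1+3\varrho)\gamma I$. Each of these perimeters then has face weight at least $c\varrho^3$ in $\mathbb EY_n$. All other terms in (3.1) are nonnegative. Since $\Lambda(n)=(\gamma-1)I+O(\varrho T)$, the lemma follows. ∎

**Proposition 4.2.** *Uniformly for $\theta\asymp\theta_L$,*
$$\log\mathbb P(\lambda_1\ge2\cosh\theta)=-I(\theta)+O(T^{1-c}).$$

*Proof.* The upper bound follows from (3.3) and Markov's inequality.

For the lower bound, define $\tau\ge0$ by $2\cosh\tau=\max(2,\|H\|)$. If $2n+1=3(2m+1)$, then $D_n=D_m(1+\mathsf T_{2m+1})$, and hence $Y_n\le e^{4(2m+1)\tau}Y_m$. Hölder's inequality gives
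$$\mathbb EY_n\le\big(\mathbb Ee^{(4n+2)\tau}\big)^{2/3}\big(\mathbb EY_m^3\big)^{1/3}.$$
In the other direction,
$$e^{4n\tau}\le C(1+n\tau)^4\big(1+Y_n(H)+Y_n(-H)\big),\qquad 1+n\tau\le Te^{n\tau/T}.$$
Together with (3.3), Lemma 4.1 and monotonicity, these bounds imply
$$\log\mathbb Ee^{\alpha I\tau/\theta}=I\sup_{\mu>0}(\alpha\mu-\mu^\gamma)+O(T^{1-c}),$$
where $I=I(\theta)$, uniformly for $\alpha$ in compact subsets of $(0,\infty)$.

Put $\varrho=T^{-c/3}$ and tilt by $e^{\alpha I\tau/\theta}$ with $\alpha=\gamma(1+\varrho)^{\gamma-1}$. By Chernoff's bound, the tilted probability of $\{1\le\tau/\theta\le1+2\varrho\}$ tends to one. Undoing the tilt gives $\mathbb P(\tau\ge\theta)\ge e^{-I-C\varrho T}$. Since $H$ and $-H$ have the same law, $\mathbb P(\lambda_1\ge2\cosh\theta)$ is at least half of this. ∎

## 5. Fluctuations and localization

We now prove Theorems 1.1–1.3. Here $H$ again lives on $\mathbb T_L$.

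### 5.1. Independent boxes

Place $m=\lfloor L/N\rfloor^d$ disjoint cubes of side $N$ on a regular grid in $\mathbb T_L$. Then $\log m=T+O(\log T)$. Turn each cube into a torus by retaining the entries of $H$ inside it and adding independent entries for the wrap-around edges. Let $\tilde H$ be the direct sum of these independent matrices, extended by zero on the remaining sites.

Let $F$ be the distribution function of the largest eigenvalue of one block, and let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [5] states that $\Phi^{-1}$ of Gaussian measure is concave under Minkowski combinations of convex sets. Since the largest eigenvalue is a convex function of the matrix, $\psi=\Phi^{-1}\circ F$ is concave.

Define $b_L$ by $m(1-F(b_L))=1$. Proposition 4.2 gives $b_L-2\sim\theta_L^2$ and
$$\psi(2+x\theta_L^2)/\sqrt{2T}\to x^{\gamma/4},\qquad x>0.$$
By concavity, the one-sided derivatives converge locally uniformly as well. Therefore
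$$\psi(b_L+a_Ly)-\psi(b_L)=(y+o(1))/\sqrt{2T},$$
and the normal tail formula gives $m(1-F(b_L+a_Ly))\to e^{-y}$.

By (3.4) and Proposition 4.2, the probability that some block has two eigenvalues above $b_L+a_Ly$ is at most
$$\exp\{CT^{1-c}-cTA^{-500}\}\to0.$$
The Poisson limit theorem for independent variables now proves all three theorems for $\tilde H$. We take $x_i$ to be the center of the block containing the $i$th eigenvector, noting that $N\le T^7W^{6/(6-d)}$.

### 5.2. Comparison with the original matrix

Put $n=\lceil\gamma T/(2\theta_L)\rceil$ and $r=T^5\ell(\theta_L)$. Let $\mathcal I$ be the set of sites whose $r$-neighborhood lies in one cube. Its complement has density $O(1/T)$. We claim that
$$\mathbb E\big\|(P_n(H)-P_n(\tilde H))\mathbf 1_{\mathcal I}\big\|_{\rm HS}^2\to0.\tag{5.1}$$

Use $D_n^2=\mathsf U_{2n}+2\sum_{j<2n}\mathsf U_j$. For $x\in\mathcal I$, expand $\mathbb E|P_n(H)_{xy}-P_n(\tilde H)_{xy}|^2$ into two squares and a cross term. Each is a sum of nonnegative weights over one-face maps with two distinguished corners. This includes the cross term, since a leaf inside one factor involves only one of the matrices.

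Labelings that stay within distance $r$ of $x$ have the same weight in all three sums, so they cancel. Discard the remaining cross terms, which enter with a minus sign, and apply Lemma 3.1(b). The expectation in (5.1) is at most
$$T^Ce^T\sum_{s\ge-1}\Big(\frac{CT}{s+2}\Big)^{(\gamma-1)s}\exp\Big(-\frac{cT^{9/2}}{s+2}\Big).$$
Splitting the sum at $s=T^2$ shows that it tends to zero.

Let $\Pi=P_n/P_n(b_L)$. The polynomial $\Pi$ is nonnegative and increasing on $[2,\infty)$, and $P_n(b_L)\to\infty$. The formula for $D_n$ gives, locally uniformly in $y$,
$$\Pi(b_L+a_Ly)\to e^y,\qquad\sup_{[-b_L-a_Ly,\,2]}\Pi\to0.\tag{5.2}$$

Write $\mu_i$ and $\tilde\mu_i$ for the decreasing eigenvalues of $X=\Pi(H)$ and $\tilde X=\Pi(\tilde H)$. By Section 5.1, (5.2) and the symmetry of the law of $\tilde H$, the vector $(\log\tilde\mu_i)_{i\le k}$ has the Poisson limit in Theorem 1.2.

The eigenvalues of $X$ are almost surely simple, because their discriminant is a nonzero polynomial in the entries of $H$. By translation invariance, each eigenvector has expected mass $O(1/T)$ outside $\mathcal I$. Thus $\|\mathbf 1_{\mathcal I}v\|=1-o(1)$ in probability, uniformly over unit vectors $v$ in the span of the top $k$ eigenvectors. Since $X\ge0$,
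$$\langle\mathbf 1_{\mathcal I}v,X\mathbf 1_{\mathcal I}v\rangle\ge\mu_k\|\mathbf 1_{\mathcal I}v\|^4.$$
The min–max principle and (5.1) give $\tilde\mu_k\ge(1-o(1))\mu_k-o(1)$ in probability. The reverse inequality follows in the same way, using cyclic translations of the blocks. Hence $\mu_k-\tilde\mu_k\to0$ in probability.

In particular, $\Pi(\lambda_1)$ is tight, so $(\lambda_1-b_L)_+/a_L$ is tight. The same holds for $-H$. By (5.2), $\mu_i=\Pi(\lambda_i)$ for all $i\le k$ with probability tending to one. This proves Theorem 1.2. Theorem 1.1 follows because $a_L=o(\theta_L^2)$.

Finally,
$$\|(\tilde X-\mu_i)v_i\|\le\|(\tilde X-X)\mathbf 1_{\mathcal I}\|+(\mu_1+\tilde\mu_1)\|\mathbf 1_{\mathcal I^c}v_i\|\to0$$
in probability. The limiting Poisson points are distinct, so $v_i$ is within $o(1)$, up to a phase, of the $i$th eigenvector of $\tilde H$. This proves Theorem 1.3. ∎

## Appendix

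### A.1. Covering a graph by two trees

**Lemma A.1.** *Let a connected multigraph have no loop at a vertex of degree three. Suppose it has a leaf or satisfies $|E|-|V|\ge3$. Then two spanning trees cover all but at most $\xi=\sum_v(\deg v-3)_+$ edges.*

*Proof.* If there is no leaf and $|V|\le2$, then $|E|-|V|+1\le2|E|-3|V|\le\xi$, so one tree suffices. In the other cases we delete edges in three stages, lowering $\xi$ by at least the number deleted.

First delete the loops. At a vertex with $l\ge1$ loops and $k\ge1$ other half-edges, $(k,l)\ne(1,1)$. Hence $(k+2l-3)_+-(k-3)_+\ge l$.

Next reduce every edge multiplicity to at most two. Whenever this is needed, the graph is connected and has at least three vertices, so one endpoint has degree at least four.

Finally, delete edges at vertices of degree at least four until no such vertex remains.

Every set of $k$ vertices now spans at most $2(k-1)$ edges. By Nash-Williams' theorem [14], this condition implies that the edges split into two forests. Extend both to spanning trees of the original graph. ∎

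### A.2. Counting maps

**Lemma A.2.** *There are at most $C^nn^{2g}$ rooted connected maps with $n$ edges and genus $g$.*

*Proof.* The numbers $\epsilon_g(n)$ of rooted one-face maps satisfy the Harer–Zagier recursion [10],
$$(n+1)\epsilon_g(n)=(4n-2)\epsilon_g(n-1)+(n-1)(2n-1)(2n-3)\epsilon_{g-1}(n-2).$$
By induction, $\epsilon_g(n)\le5^nn^{2g}$. In a general map, delete the edges dual to a spanning tree of the dual graph. This leaves a one-face map of genus $g$. The deleted edges are noncrossing chords of its face and can be restored in at most $C^n$ ways. ∎

### A.3. Variational bounds

**Lemma A.3.** *On a continuous torus of large side $K$, we have $\|R_1\|_*\le\kappa_d+Ce^{-cK}$. For bounded $\psi\ge0$, the second eigenvalue of $\psi^{1/2}R_1\psi^{1/2}$ is at most $2^{-1/3}\|R_1\|_*\|\psi\|_3$.*

*Proof.* By duality,
$$\rho:=\|R_1\|_*^{-1}=\min\{\|h\|_{H^1}^2:\|h\|_3=1\}\le C.$$
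A minimizer $h\ge0$ solves $h-\Delta h=\rho h^2$. In each coordinate direction there is a slab of width $K/8$ on which $\int h^3\le1/8$. If $\chi$ is supported in this slab, testing the equation with $\chi^2h$ gives
$$\|\chi h\|_{H^1}^2=\rho\int h(\chi h)^2+\int|\nabla\chi|^2h^2\le\tfrac12\|\chi h\|_{H^1}^2+\int|\nabla\chi|^2h^2.$$
Take $\chi=e^{D/4}-1$, where $D$ is the distance to the complement of the slab. Then $|\nabla\chi|^2\le(1+\chi^2)/8$, so $\|\chi h\|_{H^1}\le C$.

Thus $h$ has $H^1$ norm $O(e^{-cK})$ on the central slab of unit width. Cutting $h$ off there in each direction gives a test function on $\mathbb R^d$. This proves the first assertion.

Suppose the second eigenvalue $\nu$ is positive. There is then a solution of $\nu(1-\Delta)h=\psi h$ that changes sign, because it is orthogonal in $L^2(\psi)$ to the positive principal eigenfunction. Testing with $h_+$ and $h_-$ gives
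$$\nu\le\|R_1\|_*\,\|\psi\mathbf 1_{\{\pm h>0\}}\|_3$$
for both signs. One of these two norms is at most $2^{-1/3}\|\psi\|_3$. ∎
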